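# Knudsen diffusion from deterministic billiards in rough channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a point particle moving by specular reflections in a channel whose walls carry a microstructure of period $\varepsilon$. The theory of random billiards replaces this motion by a Markov chain, postulating that each wall collision starts at a fresh uniform point of a period cell. We derive the postulate from the mechanics. For almost every smooth wall, in slabs of any dimension and in circular pipes, the deterministic motion converges to the random billiard as $\varepsilon\to0$. In the plane the approximation lasts for $\varepsilon^{-c}$ collisions, and the particle converges to Brownian motion with normalization $\sqrt{t\log t}$. No hyperbolicity is assumed. When part of the wall is a flat plateau, the postulate is false. We identify the process that replaces the random billiard and show that the normalization becomes $\sqrt t\,\log t$, with an explicit variance depending only on the length of the plateau.

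## 1. Introduction and general definitions

We study a billiard particle in a channel with finely corrugated walls. This section poses the question and fixes the definitions. The main results are stated in Section 2.

### 1.1 The outflow experiment and the main question

A dilute gas is released at the middle of a long channel, and the time at which each molecule leaves is recorded. The molecules do not meet. They reflect specularly from a periodic relief whose period $\varepsilon$ is small compared with the channel width. For a planar channel of length $2L$, Chumley, Feres and Zhang [CFZ] obtained an exit time of order $L^2/(\mathcal D\log L)$ and expressed $\mathcal D$ through the spectrum of a collision operator determined by the relief. The case of diffuse reflection goes back to [BGT].

Their model, the random billiard of [FY], assumes that every encounter with the wall starts at a uniform point of a period cell, independently of the past. Later work [CFG, BKT] also builds randomness into each collision. The mechanical system has no such supply of randomness. Our question is whether it nevertheless behaves as the model says, and for long enough to diffuse.

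Plakhov [Pl] and Angel, Burdzy and Sheffield [ABS] obtain random reflection laws as limits of deterministic mirrors, for a single reflection. Bardos, Golse and Colonna [BGC] derive diffusion between plates from a deterministic rule, but the rule is a toral automorphism. With dispersing walls the channel is essentially a periodic Lorentz gas, for which there is the limit theorem of Szász and Varjú [SV].

A smooth relief, however, always has focusing parts. The billiard then resembles the standard map with parameter $1/\varepsilon$, and elliptic islands are expected. For the standard map, Blumenthal, De Simoi and Zhang [BDZ] proved a diffusion limit over polynomially long times. That is the closest earlier result we know.

We show that the answer is yes for typical walls and no for walls with a flat top. The second case includes one of the examples of [CFZ].

### 1.2 Microstructures and scattering maps

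A *microstructure* is a closed $\mathbb Z^d$-periodic solid in $\mathbb R^d\times\mathbb R$ with piecewise smooth boundary. It lies in $\{y\le0\}$, touches $\{y=0\}$, and contains a lower half-space. Its intersection with $\{y=0\}$ is the *plateau*. The complement $O\subset\mathbb T^d$ of the plateau is the *opening*, assumed nonempty. If the plateau is a null set, we put $O=\mathbb T^d$.

A unit speed particle crossing $O$ at $x$, with tangential velocity $p$ in the unit ball $\mathbb B^d$, makes a *visit* to the microstructure. It returns at $x'$ with tangential velocity $p'$. The *scattering map* $S(x,p)=(x',p')$ preserves the normalized Lebesgue measure $\mu$ on $\mathcal X=O\times\mathbb B^d$. The law of $p$ under $\mu$ is Knudsen's cosine law. The *collision operator* of the opening is
$$Pg(p)=|O|^{-1}\int_O g(p'(x,p))\,dx .$$
We say that $P$ *has a gap* if $\langle g,(I-P)g\rangle\ge c\|g\|^2$ for some $c>0$ and all $g$ in $L^2_0$, the square integrable functions of mean zero.

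We consider two kinds of channel. In both, a crossing of the channel preserves $p$ and moves the point of contact by a vector $Z(p)$.

* In the *slab* $\mathbb R^d\times[0,1]$, the lower wall is the microstructure scaled by $\varepsilon$ and the upper wall is its mirror image. Here $Z(p)=p/\sqrt{1-|p|^2}$. The *planar channel* is the case $d=1$.
* In the *pipe* of radius $1$ in $\mathbb R^3$, we have $d=2$ and $2\pi/\varepsilon\in\mathbb N$. The point $(x,y)$ is placed at angle $\varepsilon x_1$, axial coordinate $\varepsilon x_2$ and radius $1-\varepsilon y$. With $w=\sqrt{1-p_2^2}$,
$$Z(p)=\Big(2\arccos\frac{p_1}{w},\ \frac{2p_2\sqrt{1-|p|^2}}{w^2}\Big),\qquad \det DZ=-\frac4{w^4}.$$

In both cases $DZ$, $D^2Z$ and $(DZ)^{-1}$ are bounded by powers of $(1-|p|^2)^{-1}$. The curvature of the pipe deforms $S$ into a map $S_\varepsilon$ with $S_0=S$. In the slab, $S_\varepsilon=S$.

Let $z_j=(x_j,p_j)$ be the state at the start of the $j$th visit. The *mechanical orbit* satisfies
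$$(x'_{j-1},p_j)=S_\varepsilon(z_{j-1}),\qquad k_j=\min\{k\ge1:\ x'_{j-1}+k\omega_j\in O\},\qquad x_j=x'_{j-1}+k_j\omega_j, \tag{1.1}$$
with *phases* $\omega_j=Z(p_j)/\varepsilon \bmod \mathbb Z^d$. Thus the $j$th *flight* consists of $k_j$ crossings, separated by specular reflections on the plateau.

The *phase model* is the recursion (1.1) with $S$ in place of $S_\varepsilon$ and with independent uniform phases. First return maps of rotations preserve Lebesgue measure, so $\mu$ is stationary for it.

If $O=\mathbb T^d$, the $x_j$ are independent and uniform, and the phase model is exactly the random billiard of [CFZ]. If there is a plateau, the two differ: the phase model keeps the same $\omega_j$ through all the reflections of a flight.

**Definition 1 (Regularity).** Let $\lambda\ge2$. A pair $(z,\omega)$, with $S(z)=(x',p')$ and return time $k$ as in (1.1), is *$\lambda$-regular* if the following hold.

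(a) For $|\tilde z-z|\le1/\lambda$ and $0\le\varepsilon\le1/\lambda$, the map $S_\varepsilon(\tilde z)$ is $C^2$ in $(\tilde z,\varepsilon)$, with first and second derivatives bounded by $\lambda$. The visit lasts at most $\lambda$ microscopic time units.

(b) At $z$ we have $\|(\partial_xp')^{-1}\|\le\lambda$ and $1-|p'|^2\ge1/\lambda$.

(c) We have $k\le\lambda$, and $x',x'+\omega,\dots,x'+k\omega$ are at distance at least $1/\lambda$ from $\partial O$.

Let $e(\lambda)$ be the $\mu\otimes d\omega$ measure of the irregular pairs. The microstructure is *nondegenerate* if $e(\lambda)\to0$, and *tame* if $e(\lambda)=O(\lambda^{-\gamma})$ for some $\gamma>0$.

Condition (c) is empty when $O=\mathbb T^d$. When $O$ is an interval it fails with probability $O(1/\lambda)$, because for fixed $\omega$ the points $x'+j\omega$, $0\le j<k$, cover the circle at most once as $x'$ ranges over $O$.

To speak of typical walls, fix any $f_0\in C^4(\mathbb T^d)$ and any $\sigma>0$, however small, and put
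$$f=f_0+\sigma\sum_{n\in\mathbb Z^d}(1+|n|)^{-s}\gamma_ne_n,\qquad s=d+5 .$$
Here $(e_n)$ is the real Fourier basis and the $\gamma_n$ are independent standard Gaussians. The wall is the graph of $f-\max f$. It is drawn once and then kept fixed.

**Proposition 1.** *For almost every $f$ the microstructure is nondegenerate. If $d=1$, then almost surely it is tame, and $f$ has a single maximum point per period, at which $f''<0$.*

## 2. Mechanical flight and diffusivity

### 2.1 Derivation of the random flight

The mechanical orbit and the phase model both start with $z_0$ distributed according to $\mu$. Quantities of the phase model carry a tilde.

**Theorem 1 (Mechanical derivation).** *There is $C=C(d)$ such that, for every microstructure in the slab or the pipe and all $\varepsilon,\lambda,N$, the mechanical orbit and the phase model can be coupled so that*
$$k_j=\tilde k_j\quad\text{and}\quad |z_j-\tilde z_j|\le\varepsilon\lambda^C\qquad(j\le N)$$
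*outside an event of probability $2Ne(\lambda)+N\varepsilon\lambda^C$.*

The displacement and duration of a flight are $k_j$ times smooth functions of $p_j$, and a regular visit lasts at most $\varepsilon\lambda$. So, after enlarging $C$, the positions of the two particles along the channel stay within $N\varepsilon\lambda^C$ of each other during the first $N$ flights. This has two consequences.

1. For a nondegenerate wall, the error tends to zero for some $N=N(\varepsilon)\to\infty$. For a tame wall, taking $\lambda=\varepsilon^{-1/(2C)}$ makes it $O(\varepsilon^c)$ for $N\le\varepsilon^{-c}$, with some $c>0$.
2. On these time scales, any diffusion limit of the phase model is also a limit of the deterministic billiard. For nondegenerate walls without plateau, this gives mechanical meaning to the spectral formula for $\mathcal D$ in [CFZ], wherever the hypotheses of that paper hold.

### 2.2 Diffusivity and exit time

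We now take the planar channel. Let $X^\varepsilon(t)$ be the horizontal displacement of the mechanical particle, and let $T^\varepsilon_L$ be the first time at which $|X^\varepsilon|=L$. Let $B$ be standard Brownian motion and $T$ its exit time from $[-1,1]$. Convergence of paths is in distribution in $C[0,\infty)$.

**Theorem 2 (Diffusion limit).** *Let the wall be the graph of a tame $C^2$ profile with a single maximum point per period, at which $f''<0$. By Proposition 1, almost every profile qualifies. There is $c>0$ such that, as $t,L\to\infty$ with $t,L\le\varepsilon^{-c}$,*
$$\frac{X^\varepsilon(t\,\cdot)}{\sqrt{t\log t}}\Rightarrow\frac{B}{\sqrt\pi},\qquad \frac{\log L}{L^2}\,T^\varepsilon_L\Rightarrow\frac\pi2\,T .$$

This is the exit law of [CFZ], with their baseline diffusivity $\mathcal D_0=2/\pi$, for a particle whose only randomness is its initial condition.

**Theorem 3 (Walls with a plateau).** *Let $O$ be an interval of length $\ell=1-h$, where $0<h<1$. Suppose that the microstructure is tame and that $P$ has a gap. With $\phi$ denoting Euler's function, put*
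$$c_h=\sum_{1\le q<1/\ell}\frac{\phi(q)}q\,(1-q\ell)^2 ,$$
*so that $c_h=h^2$ for $h\le\frac12$. There is $c>0$ such that, as $t,L\to\infty$ with $t,L\le\varepsilon^{-c}$,*
$$\frac{X^\varepsilon(t\,\cdot)}{\sqrt t\,\log t}\Rightarrow\sqrt{\frac{c_h}{2\pi}}\;B,\qquad \frac{\log^2L}{L^2}\,T^\varepsilon_L\Rightarrow\frac{\pi}{2c_h}\,T .$$

The theorem applies to semicircles separated by flats, and to almost every smooth cell separated by flats. For the semicircles, the random billiard has an exit time of order $L^2/\log L$, with the constant computed in [CFZ]. The mechanical particle leaves sooner by an unbounded factor, and the shape of the cavity plays no role.

The reason is that $n$ successive plateau reflections after a visit have probability of order $n^{-2}$, whereas the random billiard assigns them probability $h^n$. A similar arithmetic mechanism makes the linear Boltzmann equation fail for the periodic Lorentz gas [BGW, G, MS].

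The results have the following limits.

* The exponent $c$ is small and depends on the wall, and we prove nothing after time $\varepsilon^{-c}$.
* Proposition 1 does not decide a prescribed profile such as the sinusoid.
* For $d\ge2$ we prove that typical walls are nondegenerate, but not that they are tame.

Section 3 proves Theorem 1 and reduces Theorems 2 and 3 to four lemmas. Section 4 treats the semicircle and proves Proposition 1. The proofs of the lemmas are collected in Section 5.

## 3. The main limit theorems

### 3.1 Proof of the mechanical derivation

We show that a typical model path is shadowed by a true orbit, and that the shadowing map almost preserves measure. The first step is the contraction argument of the anti-integrable limit [AA].

Below, $C$ depends only on $d$ and may increase from line to line. The theorem is empty unless $N\varepsilon\lambda^C<1$, so we may assume that $N\varepsilon\lambda^C$ is small for each $C$ that we meet.

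Give $Y=\mathcal X\times(\mathbb T^d)^N$ the product probability measure. For $\eta\in[0,\varepsilon]$, a point $y=(z_0,\omega_1,\dots,\omega_N)$ generates an *$\eta$-path*, obtained by running (1.1) with $S_\eta$ and these phases. The $0$-paths are those of the phase model. The *defects* of an $\varepsilon$-path are
$$\Psi_j=\omega_j-Z(p_j)/\varepsilon\in\mathbb T^d,\qquad 1\le j\le N .$$
Since $p_j$ depends only on $z_0,\omega_1,\dots,\omega_{j-1}$, the pair $(z_0,\Psi)$ is another system of coordinates on $Y$, in which the measure is again the product measure. Mechanical orbits are the $\varepsilon$-paths with $\Psi=0$.

Call a $0$-path *regular* if $(z_j,\omega_{j+1})$ is $\lambda$-regular for all $j<N$ and $z_N$ satisfies (a) and (b). By stationarity this fails with probability at most $2Ne(\lambda)$. Fix a regular path $y$.

*Velocities as coordinates.* By (a), (b) and the implicit function theorem, the equation $S_\eta(x,p)=(x',p')$ can be solved near the $j$th visit of $y$ in the form
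$$x=a_j^\eta(p,p'),\qquad x'=b_j^\eta(p,p').$$
The solution is unique in a neighborhood of size $\lambda^{-C}$. Its first and second derivatives in $(p,p',\eta)$ are at most $\lambda^C$, and $|\det\partial_{p'}a_j^\eta|\ge\lambda^{-C}$.

By (c), the return times $k_j$ do not change in such neighborhoods. Hence the $\eta$-paths near $y$ are parametrized by their velocities $\mathbf p=(p_0,\dots,p_{N+1})$, ranging over a box of radius $\lambda^{-C}$ in the maximum norm. Their phases are
$$\Omega_j^\eta(\mathbf p)=k_j^{-1}\big(a_j^\eta(p_j,p_{j+1})-b^\eta_{j-1}(p_{j-1},p_j)\big)+\text{const}.$$
The change of variables is triangular, so the measure on $Y$ becomes $F^\eta(\mathbf p)\,d\mathbf p$, where
$$F^\eta=\text{const}\cdot\prod_{j=0}^N\big|\det\partial_{p'}a_j^\eta\big|\prod_{j=1}^Nk_j^{-d}.$$
The function $\log F^\eta(\mathbf p)$ is $N\lambda^C$-Lipschitz in $(\mathbf p,\eta)$.

Let $\hat y$ be the $\varepsilon$-path with the same velocities as $y$. Lift $\Psi$ continuously to the box so that $\Psi(\hat y)\in[-\frac12,\frac12)^{dN}$. Then
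$$\Psi_j=\Omega_j^\varepsilon-Z(p_j)/\varepsilon+n_j$$
with constant integer vectors $n_j$.

*Shadowing.* Fix $p_0$ and $p_{N+1}$. For $|\chi|_\infty\le1$, the equations $\Psi=\chi$ read
$$p_j=Z^{-1}\big(\varepsilon(\Omega_j^\varepsilon(\mathbf p)+n_j-\chi_j)\big),\qquad 1\le j\le N,$$
with local inverses of $Z$. The right side is a contraction with constant $\varepsilon\lambda^C$, and it moves the center of the box by at most $\varepsilon\lambda^C$. There is therefore a unique solution in the box, and it is within $\varepsilon\lambda^C$ of the center.

For $\chi=0$ the solution is a mechanical orbit $y^*$. It has the same $k_j$ as $y$, and its states and phases are within $\varepsilon\lambda^C$ of those of $y$. Define
$$\Theta(y)=\big(z_0(y^*),\Psi(\hat y)\big)\in\mathcal X\times(\mathbb T^d)^N .$$

*The Jacobian.* The map $y\mapsto\hat y$ has Jacobian $F^\varepsilon/F^0=\exp O(N\varepsilon\lambda^C)$. On $\varepsilon$-paths, use the local coordinates $(p_0,p_{N+1},\chi)$. In them the measure has density
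$$\mathcal J=\frac{F^\varepsilon}{|\det\partial\Psi/\partial(p_1,\dots,p_N)|}.$$
The matrix in the denominator is $-\varepsilon^{-1}\operatorname{diag}(DZ(p_j))\,(I+E)$, where $E$ is block tridiagonal with entries at most $\varepsilon\lambda^C$. As $\chi$ varies, the velocities move by at most $\varepsilon\lambda^C$. Therefore
$$\mathcal J(p_0,p_{N+1},0)/\mathcal J(p_0,p_{N+1},\chi)=\exp O(N\varepsilon\lambda^C).$$

The measure is uniform in the coordinates $(p_0,x_0,\chi)$, so $\mathcal J$ is also a constant multiple of $|\det\partial x_0/\partial p_{N+1}|$. The map $\hat y\mapsto\Theta(y)$ replaces $x_0(p_0,p_{N+1},\chi)$ by $x_0(p_0,p_{N+1},0)$ and fixes $p_0$ and $\chi$. Its Jacobian is thus the ratio just estimated. So, off a null set, $\Theta$ is locally the restriction of a diffeomorphism with Jacobian $\exp O(N\varepsilon\lambda^C)$.

*Injectivity.* Suppose two regular paths have the same image under $\Theta$. They have the same shadowing orbit $y^*$, so each lies in the chart of the other. Their lifts of $\Psi$ both vanish at $y^*$ and hence agree. Their velocities then solve the same equations, with the same $p_0$ and $p_{N+1}$. By uniqueness the paths coincide.

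*Conclusion.* By change of variables, for every measurable $A\subset\mathcal X$,
$$\mathbb P\big(y\text{ is regular and }z_0(y^*)\in A\big)\le e^{N\varepsilon\lambda^C}\mu(A).$$
Accept a regular path with probability $e^{-N\varepsilon\lambda^C}$, and in that case start the mechanical orbit at $z_0(y^*)$. The resulting subprobability law of the starting point is at most $\mu$. Complete it to $\mu$ on the remaining event. This is the required coupling. ∎

### 3.2 Outline of proof of the diffusion limits

For a function $W$, write $W_t=W1_{\{|W|\le t\}}$. The first lemma is a form of the martingale method for infinite variance.

**Lemma 1.** *Let $(\xi_j)$ be a stationary Markov chain with operator $Q$, where $I-Q$ is invertible on $L^2_0$. Let $W$ have a symmetric law. Suppose that for some $b\in\{1,2\}$ and $v>0$,*
$$\mathbb EW_t^2\sim v\log^bt,\qquad \mathbb P(|W|>t)=O(t^{-2}\log^{b-1}t),\qquad \|QW_t\|^2=o(\log^bt).$$
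*Then the process $u\mapsto(2^{-b}v\,n\log^bn)^{-1/2}\sum_{j\le nu}W(\xi_j)$ converges in distribution to $B$.*

Under the cosine law in the plane,
$$\mathbb EZ_t^2=\log t+O(1),\qquad \mathbb P(|Z|>t)=O(t^{-2}). \tag{3.1}$$
The next lemma handles a smooth peak. For symmetric cells, the gap was proved in [CFG].

**Lemma 2.** *For a profile as in Theorem 2, $P$ has a gap and $\|PZ_t\|^2=o(\log t)$.*

The last two lemmas concern the setting of Theorem 3. Let $k(x,\omega)$ be the return time of $x\in O$ under rotation by $\omega$.

**Lemma 3.** *For independent uniform $x\in O$ and $\omega\in\mathbb T$, we have $\mathbb P(k>n)\sim c_h/(\ell n^2)$. Moreover, $\mathbb E[k\mid x]$ is square integrable.*

**Lemma 4.** *Let $Q$ be the operator of the chain $\xi_j=(x'_{j-1},p_j,\omega_j)$ of the phase model. Then $I-Q$ is invertible on $L_0^2$, and $\|Qg\|=\|\int g\,d\omega\|$ for all $g\in L^2$.*

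*Proof of Theorems 2 and 3.* Every flight lasts at least one unit of time. By Theorem 1 and tameness, it is enough to prove the limits for the phase model.

Without a plateau, apply Lemma 1 to the chain $(p_j)$ and $W=Z$. By (3.1) and Lemma 2 its hypotheses hold with $b=1$ and $v=1$.

With a plateau, take the chain of Lemma 4 and $W=kZ(p)$. In the stationary law $k$ and $p$ are independent. Lemma 3 gives $\mathbb E[k^2;k\le r]\sim(2c_h/\ell)\log r$. Together with (3.1), this yields
$$\mathbb EW_t^2=\int_1^t\mathbb E[k^2;k\le r]\,\frac{dr}r+O(\log t)\sim\frac{c_h}{\ell}\log^2t,$$
$$\mathbb P(|W|>t)\le C\,\mathbb E\min(1,k^2/t^2)=O(t^{-2}\log t).$$
Also $|\int W_t\,d\omega|\le\mathbb E[k\mid x]\,|Z_t(p)|$, so $\|QW_t\|^2=O(\log t)$ by Lemmas 3 and 4. Lemma 1 therefore applies with $b=2$ and $v=c_h/\ell$.

A flight lasts $k(1-p^2)^{-1/2}$. By Kac's formula its mean duration is $\pi/(2\ell)$, where $\ell=1$ if there is no plateau. The chain is ergodic, so the ergodic theorem converts the number of flights into time. The limiting variance is $(2\ell/\pi)2^{-b}v$, which equals $1/\pi$ in the first case and $c_h/(2\pi)$ in the second.

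Finally take $t=L^2/\log^bL$. The exit time is almost surely continuous at Brownian paths, which gives the limits for $T_L^\varepsilon$. ∎

## 4. Examples

### 4.1 General technique

Consider a bounded planar cell whose wall consists of finitely many strictly convex or strictly concave $C^4$ arcs. A visit is a chain of segments. Reflections preserve the natural area on the space of oriented lines, and each line carries a bounded number of segments.

Let $\Gamma$ be the set of lines meeting the cell that are horizontal, tangent or normal to the wall, or pass through an end of an arc. It is a finite union of curves of finite length. Call a visit *$\delta$-good* if all its segments lie on lines at distance more than $\delta$ from $\Gamma$. Invariance of area gives
$$\mu(\text{the visit is not }\delta\text{-good})=O(\delta). \tag{4.1}$$

In a good visit, every collision angle $\psi$, measured from the tangent, differs from $0$, $\pi/2$ and $\pi$ by at least $c\delta$. The following are also at least $c\delta$: the vertical speed on each segment, the length of each chord between collisions, and the distance from each collision to the ends of the arcs.

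### 4.2 Semicircle microstructure

Describe a line by its direction $\alpha$ and its signed distance $\varrho$ from the center, in units of the radius. A visit with $n$ reflections acts by
$$(\alpha,\varrho)\mapsto(\alpha+2n\arccos\varrho,\ \varrho).$$
In a $\delta$-good visit, $1\le n\le C/\delta$, and $n$ is constant in a neighborhood of size $\delta^C$. The first two derivatives are at most $\delta^{-C}$, and $|\partial\alpha'/\partial\varrho|\ge2$. By (4.1) the semicircle is tame, with or without flats. Its operator has a gap by [FZ]; see also [CFZ, Section 4.2].

Thus, without flats, the limit law obtained in [CFZ] for the random flight holds for the mechanical billiard up to time $\varepsilon^{-c}$. With flats of any positive length, Theorem 3 holds instead.

### 4.3 Typical smooth walls

We prove Proposition 1. Almost surely $f\in C^4$. For almost every entry, the visit has finitely many collisions and no tangency, and then $S_\varepsilon$ is $C^2$ near that entry. So nondegeneracy amounts to $\det\partial_xp'\ne0$ almost everywhere.

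Transverse Jacobi data $(J,J')$ evolve by $\left(\begin{smallmatrix}I&rI\\0&I\end{smallmatrix}\right)$ in a free flight of length $r$. At a collision they evolve by $\left(\begin{smallmatrix}I&0\\R&I\end{smallmatrix}\right)$, up to an orthogonal change of frame. For fixed $\nabla f$ and a fixed non-tangential velocity, the symmetric matrix $R$ depends linearly and bijectively on $D^2f$.

Let $\tau$ be the final value of $J'$ for initial data $(I,0)$. Then $\partial_xp'$ is invertible exactly when $\tau$ is. In the plane,
$$|\partial_xp'|=\sqrt{(1-p^2)(1-p'^2)}\,|\tau| .$$
For a single collision $\tau=R$, which almost surely is invertible almost everywhere. It remains to treat visits with several collisions.

*An isolated chord.* On a graph, every reflection increases the vertical velocity. If no segment is horizontal, the heights of the collisions therefore decrease strictly and then increase strictly. Take the chord joining the lowest collision to the lower of its neighbors. Call a chord with endpoints above $x_1,x_2$ *$w$-isolated* if, modulo $\mathbb Z^d$, these two points are more than $w$ apart from each other and from all other collisions of the visit.

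For almost every visit the chosen chord is $w$-isolated for some $w>0$. Indeed, congruent collisions have equal heights, so only the two neighbors of the lowest collision could be congruent. Suppose they differ by $n\in\mathbb Z^d$.

* If $n=0$, the lowest collision is at normal incidence, which is a null event.
* If $n\ne0$ and $d\ge2$, the incoming velocity lies in the plane spanned by $n$ and the normal, also a null event.
* If $d=1$, then $n\neq0$ is impossible, since the visit stays between two consecutive peaks.

*Varying the curvatures.* Fix $x_1,x_2$ and $w$. Consider the finite dimensional space spanned by quadratic forms in $x-x_i$, $i=1,2$, multiplied by smooth cutoffs supported within $w$ of $x_i$. It lies in the Cameron–Martin space $H^s$ of $f$. Hence $f=f^\perp+\beta$, where $\beta$ is a nondegenerate Gaussian element of this space, independent of $f^\perp$.

Fix $f^\perp$. All values of $\beta$ for which the chord is $w$-isolated give the same trajectory. This is because $\beta$ changes neither the position nor the normal at $x_1,x_2$, and every other collision occurs where the walls agree. Only the two matrices $R_1,R_2$ vary, and $\det\tau$ is a polynomial in them.

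This polynomial is not zero. Let $(A,A')$ be the Jacobi data before the first of the two collisions, and take $R_1=tI$. The value of $J$ at the second is $rA'+(1+rt)A$. Since $(A,A')$ is a Lagrangian frame, $rA'+iA$ is invertible. So this value of $J$ is invertible for all but finitely many $t$. Varying $R_2$ then produces every Lagrangian graph. Invertibility of $\tau$ is transversality to one fixed Lagrangian subspace, and some graph has this property.

Thus, for fixed $x_1,x_2,w$, the event that the chord is isolated and $\det\tau=0$ has probability zero. The invariant measure on chords is absolutely continuous in $(x_1,x_2)$. Fubini's theorem now proves nondegeneracy.

*Tameness in the plane.* Almost surely all zeros of $f''$ are simple, by Bulinskaya's lemma [AW]. In particular $f''<0$ at a maximum. The maximum point is almost surely unique [KP, Lemma 2.6].

A good visit may contain of order $1/\delta$ collisions, because the particle can creep along a focusing arc. The following lemma shows that the derivatives still grow only polynomially.

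**Lemma 5.** *Let $f\in C^4(\mathbb T)$ have a single maximum point per period, and let all zeros of $f''$ be simple. There is $C$ such that, for small $\delta$ and every $\delta$-good visit, the Jacobi transfer matrix between any two segments has norm at most $\delta^{-C}$. Condition (a) of Definition 1 holds with $\lambda=\delta^{-C}$.*

It remains to bound $\tau$ from below. For a good visit with one collision, $|\tau|\ge c\delta$.

For a good visit with several collisions, consecutive heights differ by at least $c\delta^2$. The two neighbors of the lowest collision are at least $c\delta^2$ apart, since that collision is $c\delta$ away from normal incidence. All collisions are $c\delta$ away from the peaks. So the chosen chord is $w$-isolated with $w=\delta^3$.

Write
$$\pm\tau=(\zeta_1,\zeta_2)\begin{pmatrix}1&0\\R_2&1\end{pmatrix}\begin{pmatrix}1&r\\0&1\end{pmatrix}\begin{pmatrix}1&0\\R_1&1\end{pmatrix}\begin{pmatrix}y_1\\y_2\end{pmatrix},$$
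where $y$ and $\zeta$ account for the earlier and later parts of the visit. Transfer matrices have determinant one, so $|y|,|\zeta|\ge\delta^C$ by Lemma 5. The coefficients of $R_1R_2,\ R_1,\ R_2,\ 1$ are
$$r\zeta_2y_1,\qquad (r\zeta_1+\zeta_2)y_1,\qquad \zeta_2(y_1+ry_2),\qquad \zeta_1y_1+r\zeta_1y_2+\zeta_2y_2 .$$
Solving successively for the products $\zeta_iy_j$ shows that one coefficient has modulus at least $cr^3|y||\zeta|$.

Work on the event $\|f\|_{C^2}\le K$. There $w\le r\le C_K$, and $R_i$ is $-f''(x_i)$ times a factor at least $c_K$. Given $f^\perp$, the pair $(f''(x_1),f''(x_2))$ has density at most $Cw^{-2s}$, because the two cutoff quadratics have $H^s$ norm at most $Cw^{-s}$.

A quadratic polynomial with a coefficient of modulus at least $1$ is smaller than $\eta$ in modulus on a subset of $[-K,K]^2$ of area at most $C_K\eta^{1/2}$. Consequently
$$\mathbb P\big(\|f\|_{C^2}\le K,\ \text{the chord is }w\text{-isolated},\ |\tau|<w^{4s+9}|y||\zeta|\big)\le C_Kw^3 .$$

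Integrate over $x_1\in[0,1]$ and $|x_2-x_1|<1$, and apply Markov's inequality and the Borel–Cantelli lemma along dyadic $\delta$, for each integer $K$. Almost surely, for all small dyadic $\delta$, the exceptional pairs $(x_1,x_2)$ have area at most $w^2$. The invariant measure on chords has density at most $C/r\le C/w$, so the exceptional visits have measure $O(w)$.

Together with (4.1), this gives $|\partial_xp'|\ge\delta^C$ outside a set of measure $O(\delta)$. Hence $e(\delta^{-C})=O(\delta)$, and the wall is tame. ∎

## 5. Additional proofs

### 5.1 Proof of Lemma 5

Constants here depend on $f$. A reflection at angle $\psi$ increases the vertical velocity by at least $c\sin\psi$. Hence $\sum\sin\psi_j\le C$, and a good visit has at most $C/\delta$ collisions. Each single reflection, viewed as a map of lines, has first and second derivatives at most $\delta^{-C}$.

The horizontal velocity can change sign only when $\sin\psi\ge c$, so it does so a bounded number of times. Between sign changes the collisions advance monotonically along the wall, and no chord joins two points of the same dispersing arc. The visit therefore consists of a bounded number of single steps and a bounded number of monotone runs, each run lying on one focusing arc. It suffices to treat a run.

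Let $a$ be arclength on the focusing arc, $\rho(a)$ the distance to its ends, and $\kappa$ the absolute curvature. Since the zeros of $f''$ are simple, $\kappa\asymp\rho$. Also $|\kappa'|,|\kappa''|\le C$. For a chord of length $r$ from $(a,\psi)$ to $(a_1,\psi_1)$, the derivative of the billiard map is [CM, Chapter 2]
$$\frac1{\sin\psi_1}\begin{pmatrix}\kappa r-\sin\psi&r\\ \kappa\kappa_1r-\kappa\sin\psi_1-\kappa_1\sin\psi&\kappa_1r-\sin\psi_1\end{pmatrix}. \tag{5.1}$$
We claim that in the metric $(da/\rho)^2+(d\psi/\psi)^2$ its norm is at most
$$\exp\Big(C\int_a^{a_1}\frac{da'}{\rho(a')}\Big). \tag{5.2}$$
Put $\Delta=a_1-a$ and $u=\Delta/\rho(a)$, and fix a small $u_0>0$.

Suppose first that $u\le u_0$, and let $\bar\kappa$ be the curvature at the midpoint. Taylor's formula gives
$$\kappa,\kappa_1=\bar\kappa(1+O(u)),\qquad \psi,\psi_1=\tfrac12\bar\kappa\Delta(1+O(u)).$$
With relative error $O(u^2)$, it also gives
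$$\kappa+\kappa_1\simeq2\bar\kappa,\quad \kappa\kappa_1\simeq\bar\kappa^2,\quad \psi+\psi_1\simeq\bar\kappa\Delta,\quad r\simeq\Delta,\quad \sin\psi\simeq\psi,\quad\sin\psi_1\simeq\psi_1 .$$
Using
$$2(\kappa\psi_1+\kappa_1\psi)=(\kappa+\kappa_1)(\psi+\psi_1)+(\kappa-\kappa_1)(\psi_1-\psi),$$
we find that the lower left entry of (5.1) is $O(u^2\bar\kappa)$. The diagonal entries are $1+O(u)$, and the upper right entry is $O(\Delta/\psi)$. In the chosen metric the matrix is $I+O(u)$, which proves (5.2).

Now suppose that $u>u_0$, and let $\bar\rho$ be the maximum of $\rho$ on $[a,a_1]$. Then $r\asymp\Delta\asymp\bar\rho$. By concavity, $\rho\ge\bar\rho/3$ on the middle third of this interval. Hence $\psi,\psi_1$ and their sines are all comparable to $\bar\rho^{\,2}$.

The entries of (5.1), read by rows, are then $O(1)$, $O(1/\bar\rho)$, $O(\bar\rho)$ and $O(1)$. In the chosen metric the norm is at most $C\bar\rho/\rho(a_1)$. The integral in (5.2) is at least $\log(\bar\rho/\rho(a_1))$ and also at least a positive constant, so (5.2) holds again.

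Along a run $\rho\ge c\delta$, so the integrals in (5.2) add up to at most $C\log(1/\delta)$. The chosen metric is within a factor $\delta^{-C}$ of the Euclidean one. This proves the bound on transfer matrices.

The chain rule writes the second derivative of the whole visit as a sum of at most $C/\delta$ terms. Each term contains one second derivative of a single reflection and three transfer matrices, so the sum is at most $\delta^{-C}$.

Finally, move the entry along a segment of length $\delta^{C'}$, with $C'$ large. As long as the visit remains $\delta/2$-good, its lines move by at most $\delta/4$. By continuity it remains $\delta/2$-good throughout. This proves (a). ∎

### 5.2 Proofs of the diffusion lemmas

*Proof of Lemma 1.* Put $t=\sqrt n\,(\log n)^{b/2-1/4}$ and $s_n^2=n\,\mathbb EW_t^2$, so that $s_n^2\sim2^{-b}v\,n\log^bn$. Then $n\mathbb P(|W|>t)\to0$ and $t=o(s_n)$. We may therefore replace $W$ by $W_t$.

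Let $g=(I-Q)^{-1}QW_t$, so that $n\|g\|^2=o(s_n^2)$. The variables
$$D_j=W_t(\xi_j)+g(\xi_j)-g(\xi_{j-1})$$
are martingale differences. For fixed $u$, the expectation of $\sum_{j\le nu}g(\xi_j)^2$ is $o(s_n^2)$. It follows that the telescoping terms are uniformly negligible, that $\max_{j\le nu}|D_j|/s_n\to0$ in $L^2$, and that
$$\sum_{j\le nu}D_j^2-\sum_{j\le nu}W_t(\xi_j)^2=o(s_n^2)\quad\text{in }L^1 .$$

The same martingale decomposition bounds the variance of $\sum_{j\le n}F(\xi_j)$ by $Cn\|F\|^2$ for any $F\in L^2$. For $F=W_t^2$ this is at most $Ct^2s_n^2=o(s_n^4)$. Hence $s_n^{-2}\sum_{j\le nu}D_j^2\to u$ in probability.

These limits for the maximum and for the sum of squares are the hypotheses of McLeish's martingale invariance principle [McL, Theorem 3.2]. ∎

*Proof of Lemma 2.* Let $\theta$ and $\theta'$ be the acute angles of entry and exit with the horizontal. Place the peaks at the integers and fix $\eta>0$. For small $\theta$, a ray entering at $x\in[\eta,1-\eta]$ first meets the wall on the near side of the next peak, at a depth comparable to $\theta$. The slope there is comparable to $\sqrt\theta$, and the reflected ray leaves at once. Consequently, for each $M$,
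$$\mathbb P\big(M\theta<\theta'<1/M\ \big|\ p\big)\to1\qquad\text{as }|p|\to1. \tag{5.3}$$
By time reversal, the same holds for the reversed chain.

Let $G=\{|p|>1-\eta\}$. We claim that the operator norm of $g\mapsto P(g1_G)$ tends to zero as $\eta\to0$. Take $g$ supported in $G$, and split $\mathbb E[F(p)g(p')]$ according to the event $A=\{M\theta'<\theta<1/M\}$. By the Cauchy–Schwarz inequality, its modulus is at most
$$\|F\|\,\|g\|\Big(\sup_{p'\in G}\mathbb P(A^c\mid p')^{1/2}+\sup_{\theta<1/M}\mathbb P(\theta'<\theta\mid p)^{1/2}\Big).$$
By (5.3), the second term is small for large $M$. For that $M$, the first is small for small $\eta$. This proves the claim.

Since $Z$ is bounded off $G$, the claim and (3.1) give $\|PZ_t\|^2=o(\log t)$.

Now fix $G$ so that the norm in the claim is at most $1/4$, and let $K$ be the complementary interval. For $p\in K$, rays hitting close enough to the peak reflect only once. As $f''<0$ there, $P(p,dp')\ge c\,dp'$ on $|p'-p|<c$, uniformly in $p\in K$. Thus the form
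$$\mathcal E(g)=\langle g,(I-P)g\rangle=\tfrac12\mathbb E(g(p')-g(p))^2$$
controls the variance of $g$ on $K$.

Subtract from $g$ its mean on $K$, which does not change $\mathcal E(g)$. Then $\|g1_K\|^2\le C\mathcal E(g)$, and
$$\mathcal E(g)\ge\|g\|^2-\|g\|\big(\tfrac14\|g\|+\|g1_K\|\big)\ge\tfrac12\|g\|^2-\|g1_K\|^2 .$$
So $\operatorname{Var}g\le\|g\|^2\le C\mathcal E(g)$, which is the gap. ∎

*Proof of Lemma 3.* Let $V(n)$ be the area of the set of $(x,\omega)\in\mathbb T^2$ for which $x+\omega,\dots,x+n\omega$ all avoid $O$. Then
$$\ell\,\mathbb P(k>n)=V(n)-V(n+1).$$

By Dirichlet's theorem, $\omega=a/q+u$ with $a/q$ reduced, $q\le\lceil4/\ell\rceil$ and $q|u|\le\ell/4$. Along a residue class modulo $q$, the orbit advances in steps of length $q|u|$ and cannot jump over $O$. For large $n$, avoidance therefore forces $|u|\le C/n$.

Put $u=u'/n$. As $n\to\infty$, the orbit segment converges to $q$ equally spaced arcs of length $|u'|$. The set of $x$ for which these arcs miss $O$ has length $(1-q\ell-q|u'|)_+$. By dominated convergence,
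$$nV(n)\to\sum_q\phi(q)\int_{\mathbb R}(1-q\ell-q|u'|)_+\,du'=c_h .$$
Since $\mathbb P(k>n)$ is monotone in $n$, the first assertion follows.

For fixed $x\in O$, the same restriction on $u$ gives $\mathbb P(k>n\mid x)\le C/n$. Avoidance also requires $x+qu\notin O$, so this probability vanishes once $n>C/\operatorname{dist}(x,\partial O)$. Hence
$$\mathbb E[k\mid x]\le C\big(1+|\log\operatorname{dist}(x,\partial O)|\big),$$
which is square integrable. ∎

*Proof of Lemma 4.* We have $Q=UA$, where $A$ averages over $\omega$ and
$$Ug(x,p,\omega)=g\big(S(x+k\omega,p)\big).$$
The operator $U$ is an isometry from $L^2(\mu)$ into $L^2(\mu\otimes d\omega)$, which proves the norm identity. Also, $I-UA$ is invertible on functions of mean zero if $I-AU$ is.

Let $g\in L^2_0(\mu)$. Express $\langle g,(I-AU)g\rangle$ as half a mean squared increment, and keep only the event $k=1$. This event has probability $\ell$, and on it $\bar x=x+\omega$ is uniform in $O$ and independent of $(x,p)$. Therefore
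$$\langle g,(I-AU)g\rangle\ge\tfrac\ell2\,\mathcal I,\qquad \mathcal I=\mathbb E\big(g(x,p)-g(S(\bar x,p))\big)^2 .$$

Let $\hat g(p)$ be the average of $g$ over $x$. Then
$$\mathcal I=\|g-\hat g\|^2+\mathbb E\big(\hat g(p)-g(S(\bar x,p))\big)^2 .$$
Since $S$ preserves $\mu$, it follows that $\mathbb E(\hat g(p)-\hat g(p'))^2\le2\mathcal I$. The gap of $P$ gives $c\|\hat g\|^2\le\mathcal I$, and so $\|g\|^2\le(1+1/c)\,\mathcal I$. Thus $I-AU$ is coercive on $L_0^2(\mu)$, and hence invertible. ∎
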